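\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\lspan}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lipa}{lip_a}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pel}{\mathbb{P}}
\newcommand{\Free}{\mathcal{F}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\lipnorm}[1]{\norm{#1}_L}
\newcommand{\duality}[1]{\left\langle{#1}\right\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
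\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Uniform integrability in Lipschitz free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weakly precompact subsets of Lipschitz free spaces are known to be tight. We show that they are uniformly integrable with respect to a measure on the underlying metric space. Over subsets of reflexive spaces, this condition characterizes relative weak compactness. We deduce that $\Free(X)$ has property (V*), hence is weakly sequentially complete, for a class of Banach spaces $X$ containing $\ell_1$ and all reflexive spaces, and that $\Free(X)$ does not contain $c_0$ when $X$ has the Radon--Nikod\'ym property. In the opposite direction, $\Free(L_1)$ is isomorphic to Pe{\l}czy\'nski's universal space, and there is a separable dual Schur space whose free space is not weakly sequentially complete.
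\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a metric space with a base point $0$, and let $\Lip_0(M)$ be the Banach space of real Lipschitz functions on $M$ that vanish at $0$, normed by the Lipschitz constant $\lipnorm{\cdot}$. The evaluations $\delta(x)$, $x\in M$, generate a closed subspace $\Free(M)$ of $\Lip_0(M)^*$, called the \emph{Lipschitz free space} over $M$. Its dual is $\Lip_0(M)$. Every Lipschitz map $\Psi$ from $M$ to a Banach space $Y$ with $\Psi(0)=0$ extends to an operator $\widehat\Psi\colon\Free(M)\to Y$ of the same norm. See \cite{GK} for these facts.

Aliaga, No\^us, Petitjean and Proch\'azka \cite[Theorem 2.3]{ANPP} proved that, for complete $M$, every weakly precompact set $W\subset\Free(M)$ is \emph{tight}: for each $\ep>0$ there is a compact $K\subset M$ with $W\subset\Free(K)+\ep B_{\Free(M)}$. Aliaga, Perneck\'a and Quero \cite{APQ} extended this to V*-sets. Aliaga, Petitjean, Proch\'azka and Veeorg \cite{APPV} then strengthened the conclusion to \emph{uniform regularity}. That condition characterizes relative weak compactness only when $M$ is scattered; a separate characterization for $\R$-trees is also given in \cite{APPV}.

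The principal application in \cite{ANPP} is that $\Free(X)$ is weakly sequentially complete (WSC) for superreflexive $X$. It rests on the work of Kochanek and Perneck\'a \cite{KP} on compact subsets of such spaces, and the finite-dimensional case goes back to \cite{CDW}. The stronger property (V*) is known for free spaces over these compact sets \cite{KP} and over $\ell_p$, $1<p<\infty$ \cite{APQ}. Further results of this kind appear in \cite{JPPQ}, where the weak sequential completeness of $\Free(\ell_1)$ is recorded as an open problem.

In this paper we replace the compact set in the definition of tightness by a measure. Our main result, Theorem~\ref{thm:main}, says that for every V*-set $W\subset\Free(M)$ and every $\ep>0$ there is a compactly supported finite measure $\nu$ on $M$ such that
\begin{equation}\label{eq:UI}
\abs{\duality{\mu,f}}\leq\int_M\big(\abs{f}+\lipa f\big)\,d\nu+\ep\lipnorm{f}\qquad(\mu\in W,\ f\in\Lip_0(M)),
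\end{equation}
where $\lipa f$ is the asymptotic Lipschitz constant of $f$. We call such sets \emph{uniformly integrable}. They are uniformly regular, hence tight. Over subsets of reflexive spaces nothing stronger can be said, because there they are exactly the relatively weakly compact sets. In Section~\ref{s:UI} we prove this, together with the following consequences.
\begin{itemize}
\item $\Free(X)$ has property (V*), and so is WSC, whenever $X$ is the dual of an Asplund space with property (u). This covers all reflexive spaces, $\ell_1$, every WSC space with an unconditional basis, and the trace class.
\item $\Free(M)$ has property (V*) for every complete purely $1$-unrectifiable $M$.
\item $\Free(X)$ does not contain $c_0$ if $X$ has the Radon--Nikod\'ym property (RNP), or if $X$ is the dual of a space not containing $\ell_1$.
\end{itemize}
The main theorem itself is proved in Section~\ref{s:Proof}. The proof takes the tightness of V*-sets as its starting point. It also uses Bourgain's idea \cite{Bourgain} of cutting off uniformly small functions to produce a weakly unconditionally Cauchy series, which was adapted to free spaces in \cite{KP}; see also \cite{Mason}.

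These results suggest that $\Free(X)$ might be WSC whenever $X$ is. Section~\ref{s:Examples} shows that this is false: $\Free(L_1)$ is isomorphic to Pe{\l}czy\'nski's universal basis space, so it contains every separable Banach space. This answers negatively a question of Dutrieux and Ferenczi \cite{DF} (see also \cite{KP}), who asked whether a Banach space with a universal free space must contain a bi-Lipschitz copy of $c_0$. It also gives a dichotomy for dual spaces: $\Free(Y^*)$ contains every separable Banach space if $Y$ contains $\ell_1$, and does not contain $c_0$ otherwise. Finally, we construct a separable dual Schur space whose free space is not WSC. We do not obtain a description of all Banach spaces with a WSC free space, and the last example shows that ``WSC and RNP'' is not the answer.

\subsection{Notation}

Scalars are real, and $M$ is always a complete pointed metric space. We write $B(x,r)$ for closed balls and $[A]_r=\set{x\in M:d(x,A)\leq r}$. Unless stated otherwise, measures are finite, positive and Borel. For a Lipschitz function $f$ on $M$ we put
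\[
\lipa f(x)=\inf_{r>0}\lipnorm{f|_{B(x,r)}}.
\]
This is a seminorm in $f$ and is upper semicontinuous in $x$. If $f$ is a $C^1$ function on a Banach space, with derivative $df$, then $\lipa f(x)=\norm{df(x)}$. When $f(0)\neq0$, the symbol $\duality{\mu,f}$ means $\duality{\mu,f-f(0)}$. For bounded $W\subset\Free(M)$ we set
\[
p_W(f)=\sup_{\mu\in W}\abs{\duality{\mu,f}}.
\]

A series $\sum z_n$ in a Banach space is \emph{weakly unconditionally Cauchy} (WUC) if the sums $\sum_{n\leq N}\pm z_n$ are uniformly bounded. By convexity, the same bound then holds for all coefficients in $[-1,1]$. A \emph{convex block sequence} of $(z_n)$ is a sequence $\tilde z_k\in\conv\set{z_n:n\in I_k}$, where $I_1<I_2<\cdots$ are finite sets. Classical results used without a reference can be found in \cite{AK,DU}.

\section{Uniform integrability of V*-sets and applications}\label{s:UI}

\begin{definition}
A set $W\subset\Free(M)$ is \emph{uniformly integrable} if for every $\ep>0$ there is a compactly supported measure $\nu$ on $M$ such that \eqref{eq:UI} holds.
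\end{definition}

Such sets are bounded. Pushing $\nu$ forward shows that they are preserved by the operators $\Free(M)\to\Free(N)$ induced by Lipschitz maps $M\to N$. Following \cite{APPV}, a bounded set $W$ is \emph{uniformly regular} if for every open $U\subset M$ and $\ep>0$ there is a compact $K\subset U$ with $W\subset\Free(K\cup(M\setminus U)\cup\set0)+\ep B_{\Free(M)}$. The case $U=M$ is tightness.

\begin{proposition}\label{p:regular}
Uniformly integrable sets are uniformly regular.
\end{proposition}

\begin{proof}
Let $\nu$ satisfy \eqref{eq:UI}. Choose a compact $K\subset U$ with $\int_{U\setminus K}(1+d(x,0))\,d\nu<\ep$, and put $N=K\cup(M\setminus U)\cup\set0$. Let $f\in B_{\Lip_0(M)}$ vanish on $N$. For $\eta>0$ the function $f_\eta=\sign(f)(\abs f-\eta)^+$ vanishes near $N$, so $p_W(f_\eta)\leq2\ep$. Since $f_\eta\to f$ weak$^*$ as $\eta\to0$, we get $p_W(f)\leq2\ep$. By the Hahn--Banach theorem, $\dist(\mu,\Free(N))\leq2\ep$ for all $\mu\in W$.
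\end{proof}

A bounded subset $W$ of a Banach space $E$ is a \emph{V*-set} if $\sup_{w\in W}\abs{\duality{w,z_n}}\to0$ for every WUC series $\sum z_n$ in $E^*$. By the Schur property of $\ell_1$, every weakly precompact set (that is, every set in which each sequence has a weakly Cauchy subsequence) is a V*-set. The space $E$ has \emph{property (V*)} if its V*-sets are relatively weakly compact. This property passes to closed subspaces and implies that $E$ is WSC.

\begin{theorem}\label{thm:main}
Let $M$ be a complete metric space. Every V*-set in $\Free(M)$, and in particular every weakly precompact set, is uniformly integrable.
\end{theorem}

The proof relies on the next lemma, which will also be needed in one of the applications. It turns an infinitesimal bound on a compact set into a global bound.

\begin{lemma}\label{l:glue}
Let $F\subset M$ be nonempty and compact, and let $(u_n)$ be $L$-Lipschitz functions on $M$ that tend to $0$ uniformly on $F$. Suppose that
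\[
\lipa\Big(\sum_{n\leq N}\pm u_n\Big)(x)\leq C
\]
for all $x\in F$, all $N$ and all choices of signs. Let $r_n>0$ with $r_n\to0$. Then there are $L$-Lipschitz functions $g_n$ on $M$ such that $g_n=u_n$ on $[F]_{r_n}$, $\norm{g_n}_\infty\to0$, and $\sum_k(g_{n_k}-g_{n_k}(0))$ is WUC in $\Lip_0(M)$ for some subsequence $(n_k)$.
\end{lemma}

Both statements are proved in Section~\ref{s:Proof}. We first turn to their consequences.

\subsection{Norm compactness}

A metric space is \emph{purely $1$-unrectifiable} if it contains no bi-Lipschitz copy of a compact subset of $\R$ of positive measure. Property (V*) for free spaces over such $M$ was proved in \cite{APQ} when $M$ is locally compact and in \cite{APPV} when $M$ is scattered.

\begin{corollary}
Every uniformly integrable subset of $\Free(M)$ is relatively compact if and only if $M$ is purely $1$-unrectifiable. In that case $\Free(M)$ has property \textup{(V*)}.
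\end{corollary}

\begin{proof}
If $M$ is not purely $1$-unrectifiable, then $\Free(M)$ fails the Schur property \cite{AGPP}. So it contains a weakly compact set that is not compact, and this set is uniformly integrable by Theorem~\ref{thm:main}.

Now let $M$ be purely $1$-unrectifiable and let $W$ be uniformly integrable. Fix $\ep>0$ and $\nu$ as in \eqref{eq:UI}. By Proposition~\ref{p:regular} there is a compact $K\supset\supp\nu\cup\set0$ such that each $\mu\in W$ is within $\ep$ of some $\mu'\in\Free(K)$. By \cite{AGPP}, the set $G=\set{g\in B_{\Lip_0(K)}:\lipa g=0}$ is $1$-norming for $\Free(K)$. By \cite{DGP}, a Lipschitz function on $K$ extends to $M$ with an arbitrarily small increase of its Lipschitz constant and with no change of $\lipa$ at the points of $K$. Applying \eqref{eq:UI} to such a $3$-Lipschitz extension of $g-g_0$ gives
\[
\abs{\duality{\mu',g-g_0}}\leq\int\abs{g-g_0}\,d\nu+6\ep\qquad(\mu\in W,\ g,g_0\in G).
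\]
By the Arzel\`a--Ascoli theorem, $G$ has a finite $\ep$-net $G_0$ in $L_1(\nu)$. Hence
\[
\norm{\mu_1-\mu_2}\leq\max_{g_0\in G_0}\abs{\duality{\mu_1'-\mu_2',g_0}}+16\ep\qquad(\mu_1,\mu_2\in W).
\]
It follows that $W$ is totally bounded. The last assertion now follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Weak compactness over reflexive spaces}

Let $X$ be a Banach space and let $Y\subset X^*$ be a closed $1$-norming subspace. We denote by $\mathcal C_Y$ the algebra of functions $x\mapsto\Phi(y_1(x),\dots,y_m(x))$ with $y_i\in Y$ and $\Phi\in C^\infty(\R^m)$. The derivative of such a function is a continuous map from $X$ into a finite-dimensional subspace of $Y$. Put $\mathcal A_Y=\mathcal C_Y\cap\Lip_0(X)$. Part (a) below is a standard approximation; compare \cite{CK}.

\begin{lemma}\label{l:smooth}
\textup{(a)} The space $\mathcal A_Y$ is $1$-norming for $\Free(X)$.

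\textup{(b)} If $W\subset\Free(X)$ is bounded and not relatively weakly compact, then there are $\theta>0$ and a sequence $(f_k)$ in $B_{\mathcal A_Y}$ such that every convex block sequence $(\tilde f_k)$ satisfies $p_W(\tilde f_{k+1}-\tilde f_k)\geq\theta$ for all $k$.
\end{lemma}

\begin{proof}
(a) Let $f\in B_{\Lip_0(X)}$, let $S\subset X$ be finite with $0\in S$, and let $\eta>0$. Choose a finite $P\subset B_Y$ with $\max_{y\in P}y(p-q)\geq\norm{p-q}-\eta$ for all $p,q\in S$. The function
\[
g(x)=\min_{q\in S}\Big(f(q)+\max_{y\in P}y(x-q)\Big)
\]
satisfies $f-\eta\leq g\leq f$ on $S$. It has the form $\Phi((y(x))_{y\in P})$ with $\Phi$ a $1$-Lipschitz function on $\ell_\infty(P)$. Mollifying $\Phi$ and subtracting a constant, we see that $B_{\mathcal A_Y}$ is pointwise dense, hence weak$^*$ dense, in $B_{\Lip_0(X)}$.

(b) Define $R\colon\mathcal A_Y\to\ell_\infty(W)$ by $Rf=(\duality{\mu,f})_{\mu\in W}$. By (a), $\Free(X)$ is a closed subspace of $\mathcal A_Y^*$, and $R^*$ maps the coordinate functionals onto $W$. By Gantmacher's theorem, $R$ is not weakly compact. James' criterion \cite{James}, applied to the convex set $R(B_{\mathcal A_Y})$, gives $\theta>0$ and $f_k\in B_{\mathcal A_Y}$ such that
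\[
\dist\big(\conv\set{Rf_j:j\leq k},\conv\set{Rf_j:j>k}\big)\geq\theta\qquad(k\in\N).\qedhere
\]
\end{proof}

We can now prove an analogue of the Dunford--Pettis criterion for weak compactness in $L_1$.

\begin{theorem}\label{thm:reflexive}
Suppose that $M$ admits a bi-Lipschitz embedding into a reflexive space. Then a subset of $\Free(M)$ is relatively weakly compact if and only if it is uniformly integrable.
\end{theorem}

\begin{proof}
Necessity follows from Theorem~\ref{thm:main}. For sufficiency we may assume that $M=X$ is reflexive. Suppose that $W$ is uniformly integrable and not relatively weakly compact. Take $\theta$ and $(f_k)$ from Lemma~\ref{l:smooth} with $Y=X^*$, and take $\nu$ satisfying \eqref{eq:UI} with $\ep=\theta/3$. The pairs $(f_k,df_k)$ are bounded in the reflexive space $L_2(\nu;\R\oplus X^*)$, so some convex block sequence converges there in norm. Then \eqref{eq:UI} gives $\limsup_kp_W(\tilde f_{k+1}-\tilde f_k)\leq2\ep<\theta$, a contradiction.
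\end{proof}

The equivalence fails for every non-reflexive Banach space $M$; see Proposition~\ref{p:nonreflexive}. Note also that the free space over the Cantor set contains uniformly regular sets that are not relatively weakly compact \cite{APPV}, so the converse of Proposition~\ref{p:regular} is false.

\subsection{Property (V*) and weak sequential completeness}

A Banach space has \emph{property (u)} if for every weakly Cauchy sequence $(y_k)$ there is a WUC series $\sum h_j$ such that $y_k-\sum_{j\leq k}h_j\to0$ weakly. This property passes to closed subspaces. A space is \emph{Asplund} if its separable subspaces have separable duals. The pointwise use of property (u) in the next proof is modelled on the theorem of Cembranos, Kalton, Saab and Saab \cite{CKSS} on property (V) for $C(K;Y)$.

\begin{theorem}\label{thm:Vstar}
Let $Y$ be an Asplund space with property \textup{(u)}. Then $\Free(Y^*)$ has property \textup{(V*)}. Consequently, so does $\Free(M)$ for every $M$ that admits a bi-Lipschitz embedding into $Y^*$.
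\end{theorem}

\begin{proof}
Regard $Y$ as a $1$-norming subspace of $Y^{**}$. Suppose that $W\subset\Free(Y^*)$ is a V*-set that is not relatively weakly compact, and take $\theta$ and $(f_k)\subset B_{\mathcal A_Y}$ from Lemma~\ref{l:smooth}. We are free to replace $(f_k)$ by convex block sequences. Put $\ep=\theta/9$, and let $\nu$, with compact support $K$, be given by Theorem~\ref{thm:main}. We may assume that $\nu(K)>\ep$ and that $(f_k)$ converges uniformly on $K$.

All the $df_k$ take values in a closed separable subspace $Y_0\subset Y$. Let $(z_i)$ be norm dense in $B_{Y_0^*}$. The functions $(2^{-i}\duality{z_i,df_k})_i$, $k\in\N$, are bounded in the Hilbert space $L_2(\nu;\ell_2)$. After passing to convex blocks they converge almost everywhere. Thus $(df_k(x))_k$ is weakly Cauchy in $Y_0$ for $\nu$-almost every $x$.

Consider the set of all $(x,(h_j))\in K\times Y_0^\N$ such that $\sum h_j$ is WUC and
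\[
\lim_k\Big\langle z_i,\,df_k(x)-\sum_{j\leq k}h_j\Big\rangle=0\qquad(i\in\N).
\]
This set is Borel, and by property (u) its projection to $K$ has full measure. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris} provides a $\nu$-measurable selection $x\mapsto(h_j(x))$. Choose a Borel set $E\subset K$ with $\nu(K\setminus E)<\ep$ and a constant $C$ such that all sums $\sum_{j\leq N}\pm h_j(x)$ with $x\in E$ have norm at most $C$.

Put $s_k=\sum_{j\leq k}h_j$. On $E$, the functions $df_k-s_k$ are uniformly bounded and pointwise weakly null. As $Y_0^*$ is separable, the dual of $L_1(E,\nu;Y_0)$ is $L_\infty(E,\nu;Y_0^*)$. By dominated convergence, these functions are therefore weakly null in $L_1(E,\nu;Y_0)$. By Mazur's theorem there are convex blocks $\tilde f_k$ and $\tilde s_k$, formed with the same coefficients, such that
\begin{equation}\label{eq:mazur}
\sum_k\int_E\|d\tilde f_k-\tilde s_k\|\,d\nu<\infty .
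\end{equation}
We have $\tilde s_k=\sum_j\alpha_{kj}h_j$, where $\alpha_{kj}\in[0,1]$ is nondecreasing in $k$. So each sum $\sum_{k\leq N}\pm(\tilde s_{k+1}-\tilde s_k)$ is a combination of the $h_j$ with coefficients in $[-1,1]$. Setting $u_k=\tilde f_{k+1}-\tilde f_k$, we obtain
\[
\Big\|\sum_{k\leq N}\pm du_k(x)\Big\|\leq C+2\sum_k\|d\tilde f_k(x)-\tilde s_k(x)\|\qquad(x\in E).
\]
By \eqref{eq:mazur}, the right-hand side is bounded on some compact $F\subset E$ with $\nu(K\setminus F)<\ep$.

The functions $u_k$ are $2$-Lipschitz and tend to $0$ uniformly on $K$. Let $(g_k)$ be given by Lemma~\ref{l:glue} with $r_k=1/k$. Since $W$ is a V*-set, $\liminf_kp_W(g_k)=0$. The functions $v_k=u_k-g_k+g_k(0)$ are $4$-Lipschitz, vanish at $0$, tend to $0$ uniformly on $K$, and are constant near $F$. By \eqref{eq:UI},
\[
\limsup_kp_W(v_k)\leq4\nu(K\setminus F)+4\ep\leq8\ep .
\]
Hence $\liminf_kp_W(u_k)\leq8\ep<\theta$, which contradicts the choice of $(f_k)$.
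\end{proof}

\begin{corollary}\label{c:list}
The space $\Free(X)$ has property \textup{(V*)}, and is therefore WSC, in each of the following cases:
\begin{itemize}
\item[(i)] $X$ is reflexive;
\item[(ii)] $X$ has an unconditional basis and does not contain $c_0$, for instance $X=\ell_1$;
\item[(iii)] $X$ is the dual of an M-embedded space, for instance the trace class.
\end{itemize}
In particular, if $X$ has an unconditional basis, then $\Free(X)$ is WSC if and only if $X$ is.
\end{corollary}

\begin{proof}
Case (i) is immediate. In case (ii) the basis is boundedly complete, so $X$ is isomorphic to the dual of the closed span of the coordinate functionals. That span has a separable dual, and it has property (u) because it has an unconditional basis. For (iii), M-embedded spaces are Asplund and have property (u) \cite[Section III.3]{HWW}. The last assertion follows from (ii), because a separable $X$ embeds linearly into $\Free(X)$ \cite[Theorem 3.1]{GK}.
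\end{proof}

\subsection{Copies of \texorpdfstring{$c_0$}{c0}}

Much weaker hypotheses suffice to exclude $c_0$.

\begin{theorem}\label{thm:c0}
The space $\Free(X)$ contains no isomorphic copy of $c_0$ if either
\begin{itemize}
\item[(a)] $X=Y^*$ and $Y$ does not contain $\ell_1$, or
\item[(b)] $X$ has the RNP.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $c_0$ embeds into $\Free(X)$. Since $c_0$ does not contain $\ell_1$, it embeds into $\Free(K)$ for some compact $K\subset X$ \cite[Theorem 2.11]{ANPP}. We may assume that $K$ is convex and contains $0$. In case (b) we may also assume that $X$ is separable, and we put $Y=X^*$.

Let $(\mu_n)\subset\Free(K)$ be equivalent to the basis of $c_0$, scaled so that $\norm{\sum a_n\mu_n}\leq\max\abs{a_n}$. The set $W=\set{\sum a_n\mu_n:a\in B_{c_0}}$ is weakly precompact, hence uniformly integrable in $\Free(K)$. We have $p_W(f)=\norm{Sf}_1$, where $Sf=(\duality{\mu_n,f})_n\in\ell_1$. Since $\inf_n\norm{\mu_n}>0$, Lemma~\ref{l:smooth}(a) shows that $S(B_{\mathcal A_Y})$ is not relatively compact. By the theorems of Schur and Rosenthal there are $\theta>0$ and $g_k\in B_{\mathcal A_Y}$ with
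\begin{equation}\label{eq:l1}
p_W\Big(\sum c_kg_k\Big)\geq\theta\sum\abs{c_k}
\end{equation}
for all finitely supported $(c_k)$. Passing to a subsequence that converges uniformly on $K$, and then to the functions $(g_{2k}-g_{2k-1})/2$, we may assume that $g_k\to0$ uniformly on $K$. Put $\ep=\theta/4$ and let $\nu$ be a measure on $K$ satisfying \eqref{eq:UI}.

(a) By \eqref{eq:UI} and \eqref{eq:l1}, the pairs $(g_k,dg_k)$ are equivalent to the basis of $\ell_1$ in $L_2(\nu;\R\oplus Y)$. But $L_2(\nu;E)$ contains $\ell_1$ only if $E$ does \cite{Pisier}, so this is impossible.

(b) By \eqref{eq:l1} and the Hahn--Banach theorem, for each $\sigma\in\set{-1,1}^\N$ there is $a^\sigma\in B_{\ell_\infty}$ such that the functional $\Lambda_\sigma(f)=\sum_na^\sigma_n\duality{\mu_n,f}$ satisfies $\Lambda_\sigma(g_k)=\theta\sigma_k$ for all $k$. As $K$ is convex,
\[
\abs{\Lambda_\sigma(f)}\leq p_W(f)\leq\max_{x\in K}\norm{df(x)}\qquad(f\in\mathcal C_Y).
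\]
So there is $m_\sigma\in C(K;X^*)^*$ with $\Lambda_\sigma(f)=m_\sigma(df)$ for $f\in\mathcal C_Y$. By Singer's representation theorem, $m_\sigma$ is a regular $X^{**}$-valued measure of bounded variation.

We claim that $m_\sigma$ takes values in $X$. For $\varphi\in\mathcal C_Y$ and $x^*\in X^*$, the product rule gives
\[
\Big\langle\int\varphi\,dm_\sigma,\,x^*\Big\rangle=\Lambda_\sigma(\varphi x^*)-m_\sigma\big(x^*(\cdot)\,d\varphi\big).
\]
Let $z_n\in X$ be the image of $\mu_n$ under the linearization of the Lipschitz map $x\mapsto\varphi(x)x$ on $K$. The series $\sum z_n$ is WUC and $X$ does not contain $c_0$, so it converges unconditionally. The first term on the right is therefore $x^*(\sum a_n^\sigma z_n)$. The second term is weak$^*$ continuous on $B_{X^*}$, because bounded weak$^*$ convergent nets converge uniformly on $K$. Hence $\int\varphi\,dm_\sigma\in X$. Since $\mathcal C_Y$ is dense in $C(K)$, and thus in $L_1(\abs{m_\sigma})$, the claim follows.

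By the RNP we can write $m_\sigma=V_\sigma\nu+m_\sigma^s$, with $V_\sigma\in L_1(\nu;X)$ and $\abs{m_\sigma^s}\perp\nu$. There is an uncountable family of sign sequences, any two of which differ infinitely often. As $L_1(\nu;X)$ is separable, two of them, $\sigma$ and $\tau$, satisfy $\norm{V_\sigma-V_\tau}_1<\ep$. By singularity there is $\varphi\in\mathcal C_Y$ with $0\leq\varphi\leq1$ on $K$ and
\[
\int\varphi\,d\nu<\ep,\qquad\int(1-\varphi)\,d\big(\abs{m_\sigma^s}+\abs{m_\tau^s}\big)<\ep .
\]
Put $\Lambda=\Lambda_\sigma-\Lambda_\tau$, and note that $d(\varphi g_k)-\varphi\,dg_k\to0$ uniformly on $K$. From $\abs\Lambda\leq2p_W$ and \eqref{eq:UI} we get $\limsup_k\abs{\Lambda(\varphi g_k)}\leq4\ep$. The representation of $\Lambda$ by $m_\sigma-m_\tau$ gives $\limsup_k\abs{\Lambda((1-\varphi)g_k)}\leq2\ep$. Thus $2\theta=\limsup_k\abs{\Lambda(g_k)}\leq6\ep$, which is false.
\end{proof}

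\section{Proof of Theorem~\ref{thm:main}}\label{s:Proof}

We begin with the lemma.

\begin{proof}[Proof of Lemma~\ref{l:glue}]
We may assume $L>0$. Let $\alpha_n=\max_F\abs{u_n}$ and define
\[
h_n(x)=\big(\alpha_n+2Lr_n-L\,d(x,F)\big)^+,\qquad g_n=\max\big(-h_n,\min(u_n,h_n)\big).
\]
Then $g_n$ is $L$-Lipschitz and $\norm{g_n}_\infty\leq\alpha_n+2Lr_n\to0$. On $[F]_{r_n}$ we have $\abs{u_n}\leq\alpha_n+Lr_n\leq h_n$, so $g_n=u_n$ there. Moreover, $g_n$ vanishes outside $[F]_{s_n}$, where $s_n=2r_n+\alpha_n/L\to0$.

Put $n_1=1$ and suppose that $n_1<\dots<n_k$ have been chosen. Each of the finitely many functions $\sum_{j\leq k}\pm g_{n_j}$ has asymptotic Lipschitz constant at most $C$ on $F$. By compactness there is $\rho_k>0$ such that all of them are $(C+1)$-Lipschitz on every ball $B(z,2\rho_k)$ with $z\in F$. Choose $n_{k+1}>n_k$ with
\[
s_{n_{k+1}}\leq\rho_k\qquad\text{and}\qquad\norm{g_{n_{k+1}}}_\infty\leq2^{-k-1}\rho_k .
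\]

Fix a sum $g=\sum_{j\leq N}\pm g_{n_j}$ and two points $x\neq y$. Let $k$ be the largest index in $\set{2,\dots,N}$ such that $d(x,y)\leq\rho_{k-1}$ and at least one of $g_{n_k}(x)$, $g_{n_k}(y)$ is nonzero. If there is no such index, let $k=1$. We split $g(x)-g(y)$ into three parts.
\begin{itemize}
\item For $j>k$, either $g_{n_j}$ vanishes at both points or $d(x,y)>\rho_{j-1}$. In both cases $|g_{n_j}(x)-g_{n_j}(y)|\leq2^{1-j}d(x,y)$.
\item The term $j=k$ contributes at most $L\,d(x,y)$.
\item If $k>1$, one of the two points lies in $[F]_{\rho_{k-1}}$, so both lie in a ball $B(z,2\rho_{k-1})$ with $z\in F$. The terms $j<k$ together contribute at most $(C+1)d(x,y)$.
\end{itemize}
Hence $\lipnorm g\leq C+L+2$, as required.
\end{proof}

In the proof of the theorem we need test functions that are nearly flat with respect to a limit measure, although that measure depends on the very elements of $W$ being tested. We avoid the circularity by first working with a net indexed by all measures on a compact set.

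\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be a V*-set, which we may assume to lie in $B_{\Free(M)}$. Suppose that, for some $0<\ep<1$, no compactly supported measure satisfies \eqref{eq:UI} with $7\ep$ in place of $\ep$.

V*-sets are tight \cite[Theorem 2.7]{APQ}, so there is a compact $K\ni0$ with $W\subset\Free(K)+\ep B_{\Free(M)}$. Each $\mu\in W$ is then within $2\ep$ of a finite sum
\[
\sum_ia_i\,\frac{\delta(x_i)-\delta(y_i)}{d(x_i,y_i)},\qquad x_i\neq y_i\in K,\quad a_i\geq0,\quad\sum_ia_i\leq3 .
\]
Let $\lambda_\mu$ be the measure on $K$ obtained by placing, for every $i$, mass $a_i$ at $x_i$ and mass $a_i$ at $y_i$. Its total mass is at most $6$. If a Lipschitz function $v$ vanishes on a set $U\subset M$, then
\begin{equation}\label{eq:local}
\abs{\duality{\mu,v}}\leq\big(\lambda_\mu(K\setminus U)+2\ep\big)\lipnorm v .
\end{equation}

By assumption, for every measure $\nu$ on $K$ there are $\mu_\nu\in W$ and $f_\nu\in\Lip_0(M)$ with $\lipnorm{f_\nu}=1$ and
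\begin{equation}\label{eq:bad}
1\geq\duality{\mu_\nu,f_\nu}>7\ep+\int\big(\abs{f_\nu}+\lipa f_\nu\big)\,d\nu .
\end{equation}
The measures on $K$ are directed by their usual order. The net $(\lambda_{\mu_\nu})_\nu$ lies in a weak$^*$ compact metrizable subset of $C(K)^*$; let $\lambda$ be a cluster point. Let $\nu_*$ be the sum of $\lambda$ and a probability measure with support $K$. By the definition of a cluster point, we can choose measures $\nu_n\geq2^n\nu_*$ such that $\lambda_{\mu_{\nu_n}}\to\lambda$ weak$^*$. Write $\mu_n$, $f_n$ and $\lambda_n$ for $\mu_{\nu_n}$, $f_{\nu_n}$ and $\lambda_{\mu_{\nu_n}}$. By \eqref{eq:bad},
\[
\int\big(\abs{f_n}+\lipa f_n\big)\,d\nu_*\leq2^{-n}.
\]
As the $f_n$ are $1$-Lipschitz and $\supp\nu_*=K$, they tend to $0$ uniformly on $K$. Also, $\sum_n\lipa f_n$ is finite $\nu_*$-almost everywhere. It is therefore bounded on some compact $F\subset K$ with $\nu_*(K\setminus F)<\ep$, and $F$ is nonempty because $\ep<1$.

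For each $r>0$, weak$^*$ convergence gives
\[
\limsup_n\lambda_n(K\setminus[F]_r)\leq\lambda\big(\set{x\in K:d(x,F)\geq r}\big)<\ep .
\]
So there are positive $r_n\to0$ such that $\lambda_n(K\setminus[F]_{r_n})<\ep$ for all large $n$. Apply Lemma~\ref{l:glue} to $(f_n)$, $F$ and $(r_n)$, and let $(g_n)$ be the resulting $1$-Lipschitz functions. For large $n$, \eqref{eq:local} gives $\abs{\duality{\mu_n,f_n-g_n}}\leq6\ep$, and hence $\duality{\mu_n,g_n}>\ep$ by \eqref{eq:bad}. But a subsequence of $(g_n-g_n(0))$ forms a WUC series in $\Lip_0(M)$. This contradicts the fact that $W$ is a V*-set.
\end{proof}

\section{The free spaces over \texorpdfstring{$L_1$}{L1} and over a Schur space}\label{s:Examples}

We now examine the limits of the results in Section~\ref{s:UI}. Our examples come from vector fields. Let $X$ be a separable Banach space and let $\gamma$ be a nondegenerate centred Gaussian measure on $X$. Its Cameron--Martin space $H$ is dense in $X$. We use two standard facts.
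\begin{itemize}
\item Every Lipschitz function $f$ on $X$ has a G\^ateaux derivative $df$ at $\gamma$-almost every point \cite[Theorem 6.42]{BL}. Integration along lines parallel to elements of $H$ shows that $\lipnorm f$ is the essential supremum of $\norm{df}$.
\item For each $h\in H$ there is $\hat h\in L_2(\gamma)$ such that $\int\partial_hg\,d\gamma=\int g\hat h\,d\gamma$ whenever $g$ is Borel, locally Lipschitz on lines parallel to $h$, and $g,\partial_hg\in L_2(\gamma)$ \cite[Theorem 5.1.8]{Bogachev}.
\end{itemize}
For $V\in L_1(\gamma;X)$ define
\[
\duality{DV,f}=\int\duality{df(x),V(x)}\,d\gamma(x)\qquad(f\in\Lip_0(X)).
\]
Then $\norm{DV}\leq\norm V_1$. If $\varphi$ is bounded and Lipschitz and $h\in H$, then $D(\varphi h)$ is the Bochner integral $\int(\varphi\hat h-\partial_h\varphi)(x)\,\delta(x)\,d\gamma(x)$. By density, $D$ takes values in $\Free(X)$. This operator is studied by C\'uth and Kalenda \cite{CK}, who show that it is a quotient map. Its restriction to constant fields is a version of the lifting of Godefroy and Kalton \cite{GK}.

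\begin{proposition}\label{p:nonreflexive}
If $X$ is a non-reflexive Banach space, then $\Free(X)$ contains a uniformly integrable set that is not relatively weakly compact.
\end{proposition}

\begin{proof}
We may assume that $X$ is separable. For $v\in X$, viewed as a constant field, and $x^*\in X^*$, we have $\duality{Dv,x^*}=x^*(v)$. So $v\mapsto Dv$ is a linear isometry, and $W=D(B_X)$ is not relatively weakly compact. On the other hand, $p_W(f)\leq\int_K\lipa f\,d\gamma+\gamma(X\setminus K)\lipnorm f$ for every compact $K\subset X$, and $\gamma(X\setminus K)$ can be made arbitrarily small.
\end{proof}

The next lemma transfers dyadic martingales in $X$ and $X^*$ to $\Free(X)$ and $\Lip_0(X)$. Its proof superposes oscillations at well separated scales, as in the construction of laminates in the calculus of variations. Let $T_n=\set{-1,1}^{n-1}$ and $T=\bigcup_{n\geq1}T_n$. For $t=(t_1,\dots,t_m)\in T$ we write $t|k=(t_1,\dots,t_k)$, and $t\pm$ for the two successors of $t$. For a family $z=(z_s)_{s\in T}$ of vectors we put
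\[
S_t(z)=\sum_{n=1}^mt_n\,z_{t|(n-1)},\qquad\text{so that}\qquad S_{t\pm}(z)=S_t(z)\pm z_t .
\]

\begin{lemma}\label{l:tree}
Let $X$ be a separable Banach space and $0<\ep<1$. For each $s\in T$, let $\xi_s\in X^*\setminus\set0$ and let $E_s\subset X$ be a finite-dimensional subspace. Then there are $\mu_n\in\Free(X)$ and $f_n\in\Lip_0(X)$, with $\sum_n\norm{f_n}_\infty<\infty$, such that the following hold.
\begin{itemize}
\item[(i)] The numbers $\duality{\mu_n,f_n}$ form a nonincreasing sequence in $[1-\ep,1]$, and $\sum_{n\neq k}\abs{\duality{\mu_n,f_k}}\leq\ep$.
\item[(ii)] If $w_s\in E_s$ and $\xi_s(w_s)=c_n$ for all $n$ and all $s\in T_n$, then
\[
\sup_N\Big\|\sum_{n\leq N}c_n\mu_n\Big\|\leq2\sup_{t\in T}\norm{S_t(w)}.
\]
\item[(iii)] If $b_n\in\R$ and $\eta_s=b_n\xi_s$ for all $n$ and all $s\in T_n$, then
\[
\sup_N\Big\|\sum_{n\leq N}b_nf_n\Big\|_L\leq2\sup_{t\in T}\norm{S_t(\eta)}.
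\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $r(a)=\sign(\sin\pi a)$ and $R(a)=\int_0^ar$, so that $0\leq R\leq1$. Fix $\xi\in X^*\setminus\set0$ for the moment. The law of $\xi$ under $\gamma$ is absolutely continuous, so $r(\kappa\xi)\to0$ weak$^*$ in $L_\infty(\gamma)$ as $\kappa\to\infty$, by the Riemann--Lebesgue lemma. We claim that
\begin{equation}\label{eq:osc}
\lim_{\kappa\to\infty}\norm{D\big(\varphi\,r(\kappa\xi)\,w\big)}=0\qquad(\varphi\in L_1(\gamma),\ w\in\ker\xi).
\end{equation}
By density we may assume that $\varphi$ is bounded and Lipschitz and that $w\in H\cap\ker\xi$. Then $r(\kappa\xi)$ is constant on lines parallel to $w$, and integration by parts gives
\[
\duality{D\big(\varphi\,r(\kappa\xi)\,w\big),f}=\int f\psi\,r(\kappa\xi)\,d\gamma,\qquad\psi=\varphi\hat w-\partial_w\varphi\in L_2(\gamma).
\]
The set $\set{f\psi:f\in B_{\Lip_0(X)}}$ is compact in $L_1(\gamma)$, by pointwise sequential compactness and dominated convergence. So these integrals tend to $0$ uniformly in $f\in B_{\Lip_0(X)}$, which proves \eqref{eq:osc}.

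\emph{The construction.} Choose $\ep_t>0$ with $\sum_{t\in T}\ep_t\leq\ep$, and $u_t\in X$ with $\xi_t(u_t)=1$. We treat the nodes one at a time, level by level, starting with $U_\emptyset=X$. Suppose that the open set $U_t$ has been defined. Choose an open $O_t\subset U_t$ with $\gamma(U_t\setminus O_t)\leq\ep_t$, together with a Lipschitz function $\varphi_t\colon X\to[0,1]$ equal to $1$ on $O_t$ and to $0$ outside $U_t$. For a large number $\kappa_t$ put
\[
r_t=r(\kappa_t\xi_t),\qquad m_t=D(\one_{O_t}r_tu_t),\qquad g_t=\kappa_t^{-1}\varphi_t\,R(\kappa_t\xi_t),
\]
and define the open sets $U_{t\pm}=O_t\cap\set{r_t=\pm1}$. We take $\kappa_t$ so large that
\begin{gather}
\norm{D(\one_{O_t}r_tw)-\xi_t(w)m_t}\leq\ep_t\norm w\qquad(w\in E_t),\label{eq:c1}\\
\kappa_t^{-1}\leq\ep_t,\qquad\kappa_t^{-1}\lipnorm{\varphi_t}\leq\ep_t\norm{\xi_t},\label{eq:c2}\\
\abs{\duality{m_s,g_t}}+\abs{\duality{m_t,g_s}}\leq\ep_s\ep_t\qquad\text{for all earlier nodes }s.\label{eq:c3}
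\end{gather}
Condition \eqref{eq:c1} can be met by \eqref{eq:osc}, because the vectors $w-\xi_t(w)u_t$ lie in a finite-dimensional subspace of $\ker\xi_t$. Condition \eqref{eq:c3} can be met because, as $\kappa_t\to\infty$, we have $g_t\to0$ weak$^*$ in $\Lip_0(X)$ and $r_t\to0$ weak$^*$ in $L_\infty(\gamma)$. Finally, set
\[
\mu_n=\sum_{t\in T_n}m_t,\qquad f_n=\sum_{t\in T_n}g_t .
\]
By \eqref{eq:c2}, $\sum_n\norm{f_n}_\infty\leq\ep$.

(i) The open sets $U_t$, $t\in T_n$, are disjoint, and $dg_t=r_t\xi_t$ almost everywhere on $O_t$. Hence
\[
\duality{\mu_n,f_n}=\sum_{t\in T_n}\gamma(O_t)=\sum_{t\in T_{n+1}}\gamma(U_t).
\]
This gives the first assertion, and the second follows from \eqref{eq:c3}.

(ii) We may assume that $\norm{S_t(w)}\leq1$ for all $t$, which implies $\norm{w_s}\leq1$ for all $s$. Fix $N$ and let $T'=T_1\cup\dots\cup T_N$. For $x\in X$, let $t(x)$ be the longest node $t\in T'\cup T_{N+1}$ with $x\in U_t$. The field $V=\sum_{s\in T'}\one_{O_s}r_sw_s$ satisfies $V(x)=S_{t(x)}(w)$, so $\norm{DV}\leq1$. By \eqref{eq:c1}, $DV$ is within $\ep$ of $\sum_{n\leq N}c_n\mu_n$.

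(iii) Likewise, assume that $\norm{S_t(\eta)}\leq1$ for all $t$, so that $\norm{\eta_s}\leq1$. By the product rule and \eqref{eq:c2}, the derivative of $\sum_{n\leq N}b_nf_n$ is almost everywhere within $\ep$ of $\sum_{s\in T'}\varphi_sr_s\eta_s$. Evaluate this sum at $x$ and write $t=t(x)$. If $t\in T_{N+1}$, the value is $S_t(\eta)$. Otherwise it is $S_t(\eta)+\varphi_t(x)r_t(x)\eta_t$, a convex combination of $S_{t+}(\eta)$ and $S_{t-}(\eta)$. In both cases its norm is at most $1$.
\end{proof}

Let $\Pel$ denote Pe{\l}czy\'nski's universal basis space \cite{Pel69}. It has a basis, and every Banach space with a basis is isomorphic to a complemented subspace of it.

\begin{theorem}\label{thm:L1}
The space $\Free(L_1)$ is isomorphic to $\Pel$. In particular, it contains an isomorphic copy of every separable Banach space.
\end{theorem}

\begin{proof}
Let $Y$ be a Banach space with a basis $(e_n)$, which we may assume to be normalized and monotone. Denote the basis projections by $P_n$. We show that $Y$ is isomorphic to a complemented subspace of $\Free(L_1)$.

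\emph{Step 1: a bounded martingale whose paths describe $B_Y$.} Let $Q_n$ be the set of integer multiples of $2^{-n-2}$ in $[-2,2]$. Let $Q$ be the set of finitely supported $y=\sum y_ne_n\in B_Y$ with $y_n\in Q_n$ for all $n$. Put $\Delta=\set{-1,1}^\N$. Choose integers $0=j_0<j_1<\cdots$ and surjections $q_n\colon\Delta\to Q_n$ such that $q_n(\beta)$ depends only on the $\beta_j$ with $j_{n-1}<j<j_n$. Starting from $Z_0=0$, define functions $h_n\colon\Delta\to\R$ and $Z_n\colon\Delta\to Y$ by
\[
h_n(\beta)=\begin{cases}q_n(\beta)&\text{if }\norm{Z_{n-1}(\beta)\pm q_n(\beta)e_n}\leq3\text{ for both signs},\\0&\text{otherwise},\end{cases}
\]
and $Z_n(\beta)=Z_{n-1}(\beta)+\beta_{j_n}h_n(\beta)e_n$. Then $\norm{Z_n(\beta)}\leq3$ always, and $h_n$ depends only on the first $j_n-1$ coordinates.

Given $y\in Q$, choose $\beta^y\in\Delta$ with $\beta^y_{j_n}=1$ and $q_n(\beta^y)=y_n$ for all $n$. Since $\norm{P_{n-1}y\pm y_ne_n}\leq3$, induction gives $h_n(\beta^y)=y_n$ and $Z_n(\beta^y)=P_ny$. Taking $y=e_n$ shows that $h_n$ is not identically zero.

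\emph{Step 2: the functionals.} Let $X=L_1(\Delta)$, with the uniform probability on $\Delta$, and denote the variable in $\Delta$ by $\omega$. For $t\in T_j$, let $E_t$ be the space of functions of $\omega_1,\dots,\omega_j$, and write $t\omega=(t_i\omega_i)_{i<j}$. Define nonzero elements $\xi_t\in L_\infty(\Delta)$ by
\[
\xi_t(\omega)=\begin{cases}\omega_j\,h_n(t\omega)&\text{if }j=j_n\text{ for some }n,\\ \omega_{j+1}&\text{otherwise}.\end{cases}
\]
In the second case $\xi_t$ vanishes on $E_t$. Let $(\mu_j)$ and $(f_j)$ be given by Lemma~\ref{l:tree} with $\ep=1/5$.

\emph{Step 3: an operator $J\colon Y\to\Free(X)$.} Put $Je_n=\mu_{j_n}$. Fix $y\in Q$ and let $\beta=\beta^y$. For $t\in T_j$ consider the Riesz product $v_t$ and the function $w_t\in E_t$ given by
\[
v_t(\omega)=\prod_{i<j}(1+\beta_it_i\omega_i),\qquad w_t(\omega)=\beta_j\omega_jv_t(\omega).
\]
Each $v_t$ is a probability density supported on $\set{\omega:t\omega=(\beta_i)_{i<j}}$. Hence $\xi_t(w_t)=\beta_{j_n}h_n(\beta)=y_n$ if $j=j_n$, while $\xi_t(w_t)=0$ on all other levels. Since $v_{t\pm}=v_t\pm w_t$, we have $S_t(w)=v_t-1$, which has norm at most $2$. By Lemma~\ref{l:tree}(ii), $\norm{Jy}\leq4$.

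Every vector of norm $1/2$ in $P_NY$ is within $1/4$ of an element of $Q\cap P_NY$. So the norm $C_N$ of $J$ on $P_NY$ satisfies $C_N/2\leq4+C_N/4$. Thus $J$ extends to an operator of norm at most $16$.

\emph{Step 4: a Lipschitz map $\Psi\colon X\to Y$.} The series $\Psi=\sum_nf_{j_n}e_n$ converges uniformly. Fix $y^*\in B_{Y^*}$. Let $b_{j_n}=y^*(e_n)$, let $b_j=0$ for all other $j$, and define $\eta$ as in Lemma~\ref{l:tree}(iii). If $t\in T_j$ and $m$ is the largest index with $j_m<j$, then
\[
S_t(\eta)(\omega)=\sum_{n\leq m}t_{j_n}\omega_{j_n}h_n(t\omega)\,y^*(e_n)=y^*\big(Z_m(t\omega)\big).
\]
So $\norm{S_t(\eta)}_\infty\leq3$, and $y^*\circ\Psi$ is $6$-Lipschitz. Therefore $\Psi$ is $6$-Lipschitz.

\emph{Step 5: conclusion.} The matrix of $\widehat\Psi J\colon Y\to Y$ has entries $\duality{\mu_{j_n},f_{j_k}}$. The coordinate functionals have norm at most $2$, so by Lemma~\ref{l:tree}(i) the off-diagonal part has norm at most $2\ep$. Let $a_n$ be the diagonal entries and put $a_0=1$, $P_0=0$. The diagonal part equals
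\[
I-\sum_{k\geq1}(a_{k-1}-a_k)(I-P_{k-1}),
\]
which is within $2\ep$ of the identity $I$. Hence $\|\widehat\Psi J-I\|\leq4/5$. So $\widehat\Psi J$ is invertible, and $J$ is an isomorphism onto a complemented subspace of $\Free(L_1)$.

Apply this to $Y=\ell_2(\Pel)$, which has a basis. Conversely, $\Free(L_1)$ has the bounded approximation property \cite[Theorem 5.3]{GK}. It therefore embeds complementably into a space with a basis \cite{Pel71}, and so into $\ell_2(\Pel)$. Pe{\l}czy\'nski's decomposition method gives $\Free(L_1)\simeq\ell_2(\Pel)$, and the same argument gives $\Pel\simeq\ell_2(\Pel)$. Finally, $C[0,1]$ has a basis and contains every separable Banach space.
\end{proof}

As $c_0$ admits no bi-Lipschitz embedding into $L_1$ \cite[Chapter 7]{BL}, this answers the question of Dutrieux and Ferenczi. It also shows that Theorem~\ref{thm:c0}(a) is optimal.

\begin{corollary}
For a Banach space $Y$ the following are equivalent:
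\begin{itemize}
\item[(i)] $Y$ contains $\ell_1$;
\item[(ii)] $\Free(Y^*)$ contains every separable Banach space;
\item[(iii)] $\Free(Y^*)$ contains $c_0$.
\end{itemize}
\end{corollary}

\begin{proof}
If $Y$ contains $\ell_1$, then $Y^*$ contains $L_1$ \cite{Pel68,Hagler}, so (ii) follows from Theorem~\ref{thm:L1}. Clearly (ii) implies (iii), and (iii) implies (i) by Theorem~\ref{thm:c0}(a).
\end{proof}

Our last example shows that property (u) cannot be omitted from Theorem~\ref{thm:Vstar}. It also shows that the conclusion of Theorem~\ref{thm:c0} cannot be improved to weak sequential completeness, even for Schur spaces.

\begin{example}
There is a separable dual Banach space $X$ with the Schur property such that $\Free(X)$ is not WSC. Moreover, $X$ is an $\ell_1$-sum of spaces isomorphic to $\ell_1$.
\end{example}

\begin{proof}
Let $\mathcal S$ be the family of Schreier sets, that is, nonempty sets $A=\set{n_1<\dots<n_j}\subset\N$ with $j\leq n_1$. For such a set write $A_i=\set{n_1,\dots,n_i}$. Consider the vector space with basis $e_{A,s}$, where $A\in\mathcal S$ and $s\in T_{\max A}$. For $A$ as above and $t\in\set{-1,1}^{\max A}$ put
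\[
v_{A,t}=\sum_{i=1}^j(-1)^i\,t_{n_i}\,e_{A_i,\,t|(n_i-1)} .
\]
Let $X$ be the completion under the gauge of the absolutely convex hull of the $v_{A,t}$. Let $X_k$ be the closed span of the $e_{A,s}$ with $\min A=k$. Each $v_{A,t}$ lies in a single $X_k$, so $X$ is the $\ell_1$-sum of these spaces. Since $2e_{A,s}=\pm(v_{A,s+}-v_{A,s-})$ and $\abs A\leq\min A$, we have $k^{-1}\norm x_1\leq\norm x\leq\norm x_1$ on $X_k$. Thus $X_k\simeq\ell_1$, and $X$ has the Schur property.

The vectors $v_{A,t}$ with $\min A=k$ form a bounded countable subset of $\ell_1$. This set is compact for coordinatewise convergence. Indeed, along a subsequence, a nonempty initial part of the defining sum is constant and the indices $n_i$ of the remaining terms tend to infinity. Measures on a countable compact space are atomic, so the norm closed absolutely convex hull $B_{X_k}$ of this set is $\sigma(\ell_1,c_0)$-compact. Hence each $X_k$, and therefore $X$, is isometrically a dual space.

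For $s\in T_n$, let $E_s$ be the span of the finitely many $e_{A,s}$ with $\max A=n$, and let $\xi_s$ be the sum of the corresponding coordinate functionals. Take $(\mu_n)$ and $(f_n)$ from Lemma~\ref{l:tree} with $\ep=1/4$.

We first show that $(\mu_n)$ is weakly Cauchy. Given $A=\set{n_1<\dots<n_j}\in\mathcal S$, put $w_s=(-1)^ie_{A_i,s}$ for $s\in T_{n_i}$, and $w_s=0$ on the other levels. Each $S_t(w)$ is either $0$ or of the form $v_{A_i,t|n_i}$. By Lemma~\ref{l:tree}(ii),
\[
\Big\|\sum_{i=1}^j(-1)^i\mu_{n_i}\Big\|\leq2 .
\]
In particular $(\mu_n)$ is bounded. Suppose that $g\in\Lip_0(X)$ and $a<b$ are such that $\duality{\mu_n,g}$ is infinitely often below $a$ and infinitely often above $b$. Choosing $2k\leq n_1<\dots<n_{2k}$ alternately from these two sets of indices gives $k(b-a)\leq2\lipnorm g$ for every $k$, which is impossible.

Next we show that $(\mu_n)$ does not converge weakly. For $t'\in T$ we have
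\[
\duality{S_{t'}(\xi),v_{A,t}}=\sum_i(-1)^i\,t_{n_i}t'_{n_i},
\]
where the sum runs over those $i$ for which $t'$ has length at least $n_i$ and $t'|(n_i-1)=t|(n_i-1)$. These $i$ form an initial segment, and $t_{n_i}t'_{n_i}=1$ for all of them except possibly the last. So $\norm{S_{t'}(\xi)}\leq2$. By Lemma~\ref{l:tree}(iii), the series $f=\sum_kf_k$ has bounded partial sums, and hence converges weak$^*$ in $\Lip_0(X)$. By Lemma~\ref{l:tree}(i), $\duality{\mu_n,f}\geq1/2$ for all $n$, while $\lim_n\duality{\mu_n,f_k}=0$ for each $k$. A weak limit $\mu\in\Free(X)$ of $(\mu_n)$ would thus satisfy
\[
\tfrac12\leq\duality{\mu,f}=\sum_k\duality{\mu,f_k}=0,
\]
a contradiction.
\end{proof}

\end{document}
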